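\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{Theorem}{Theorem}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem*{NNTheorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}

\begin{document}

\title[Orbits of random square-tiled surfaces]
{Surgeries on Cylinders and the $\SL(2,\Z)$-Orbits of Random Square-Tiled Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
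We determine the $\SL(2,\Z)$-orbit of a typical square-tiled surface. Outside a set whose proportion tends to zero as $n$ grows, two surfaces tiled by $n$ squares lie in the same orbit if and only if they belong to the same stratum and have the same monodromy group. Equivalently, almost all generating pairs of $A_n$ and of $S_n$ are classified, up to Nielsen moves and relabelling, by the cycle type of their commutator.

It follows that the Teichm\"uller curve of a random square-tiled surface is defined over $\mathbb Q$, and we find the asymptotics of the index of its Veech group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Counting problems and square-tiled surfaces}

The growth of the number of closed geodesics and saddle connections on a generic flat surface is governed by the cusps of its stratum. Eskin, Masur and Zorich~\cite{EMZ} for Abelian differentials, and Masur and Zorich~\cite{MZ} for quadratic differentials, described these cusps by combinatorial data and by surgeries.

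A \emph{square-tiled surface} is a cover of the square torus branched over one point. It is never generic. Its $\SL(2,\R)$-orbit is closed, and the resulting Teichm\"uller curve takes the place of the stratum. The curve is encoded by a finite $\SL(2,\Z)$-orbit of square-tiled surfaces, and its cusps correspond to their decompositions into horizontal cylinders. The area Siegel--Veech constant and the sum of Lyapunov exponents are given by averages over this finite orbit~\cite{EKZ}. Thus the first question about a square-tiled surface is which other surfaces lie in its orbit. This is one of the basic problems of the subject, see~\cite{Zorich}.

\subsection*{Orbits in small genus}

The stratum and the monodromy group of the cover are constant on an orbit. The orbits in $\mathcal H(2)$ were classified by Hubert and Leli\`evre~\cite{HL} and by McMullen~\cite{McMullen}, and those in the Prym locus of $\mathcal H(4)$ by Lanneau and Nguyen~\cite{LN}. Conjectures of Zmiaikou~\cite{Zmiaikou} and of Delecroix and Leli\`evre~\cite[Conjecture 6.8]{MMY} predict that simple invariants suffice in other small strata; see~\cite{JM} for a recent account. For primitive surfaces in $\mathcal H^{odd}(4)$ outside the Prym locus the prediction is two orbits, with monodromy groups $A_n$ and $S_n$.

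A typical surface with $n$ squares has genus close to $n/2$. We show that the picture with two orbits is correct for almost all square-tiled surfaces.

\subsection*{Generating pairs of finite groups}

A surface with $n$ squares is a pair of permutations, and $\SL(2,\Z)$ acts on pairs by Nielsen moves. The stratum records the conjugacy class of the commutator, known in group theory as the \emph{Higman invariant}. Garion and Shalev~\cite{GS} used it to show that the number of classes of generating pairs of a finite simple group tends to infinity with the group.

The converse question, whether pairs with the same invariant are equivalent, is a finite analog of Goldman's ergodicity theorem~\cite{Goldman}. For $\SL(2,\mathbb F_p)$ it is the subject of conjectures of McCullough and Wanderley~\cite{MW}. For the class corresponding to the Markoff equation, Bourgain, Gamburd and Sarnak~\cite{BGS} found an orbit containing almost all points, and Chen~\cite{Chen} proved transitivity for large $p$. Our theorem is a counterpart of the result of~\cite{BGS} for symmetric and alternating groups.

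\section{Structure of the paper and statements of theorems}

\subsection{Invariants of pairs}

Permutations are composed from right to left. A pair $(\sigma,\tau)\in S_n^2$ defines a surface in which the square $x$ has $\sigma(x)$ on its right and $\tau(x)$ above it. A cycle of length $d+1$ of
$$c=\tau\sigma\tau^{-1}\sigma^{-1}$$
corresponds to a zero of degree $d$. The moves
$$(\sigma,\tau)\mapsto(\sigma,\tau\sigma^{\pm1}),\qquad(\sigma,\tau)\mapsto(\sigma\tau^{\pm1},\tau)$$
preserve $c$. Their orbits are called \emph{Nielsen classes}. The $\SL(2,\Z)$-orbits of surfaces are the Nielsen classes up to simultaneous conjugation.

Put $\epsilon=+1$ if $\sigma$ and $\tau$ are both even, and $\epsilon=-1$ otherwise. A \emph{random surface} is given by a uniformly distributed pair. By Dixon's theorem~\cite{Dixon}, with probability tending to one it is connected, and its monodromy group $\langle\sigma,\tau\rangle$ is $A_n$ or $S_n$ according to the sign $\epsilon$.

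Consider the Clifford algebra with anticommuting generators $e_1,\dots,e_n$ of square $1$. The vectors $[a,b]=(e_a-e_b)/\sqrt2$ generate a double cover of $S_n$ in which $\pm[a,b]$ are the lifts of the transposition $(a\,b)$. The commutator $\hat c$ of lifts of $\tau$ and $\sigma$ does not depend on the lifts. It is the \emph{lifting invariant} of Fried and Serre, see~\cite{Serre}. Both $\hat c$ and $\epsilon$ are constant on Nielsen classes. We call $(\hat c,\epsilon)$ the \emph{invariants} of the pair.

\subsection{A model cusp}

In section~\ref{ss:lengths} we construct a conjugacy class $\cK_n\subset A_n$. A surface with $\sigma\in\cK_n$ has one \emph{main} horizontal cylinder and many \emph{spare} cylinders of prime lengths. A \emph{model pair} is a uniformly distributed element of $\cK_n\times S_n$.

\begin{Theorem}
\label{th:model}
One can assign a Nielsen class $\cN(\hat c,\epsilon)$ to each value of the invariants so that a model pair lies in the class assigned to its invariants with probability $1-O(n^{-A})$, for every $A$.
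\end{Theorem}

The proof occupies sections~\ref{s:prelim}--\ref{s:nonlocal}. In section~\ref{s:shear} we twist the spare cylinders until one chosen vertical cylinder can be sheared alone. In section~\ref{s:local} we combine such shears into surgeries which rearrange the main cylinder. In section~\ref{s:nonlocal} we move the spare cylinders and connect a model pair to an independent one with the same invariants.

The next statement, proved in the appendix, shows that model pairs represent almost all orbits.

\begin{Theorem}
\label{th:transfer}
Fix a value of $\epsilon$. Conditionally on this value, the probabilities that a uniform pair and that a model pair belong to a union of Nielsen classes differ by $o(1)$, uniformly over all such unions.
\end{Theorem}

\subsection*{Main Theorem}

We shall use that $c$ is asymptotically uniform on $A_n$ in total variation, both for uniform pairs in $S_n$ and for uniform pairs in $A_n$. Indeed, by the Frobenius formula its density is $\sum_\chi\chi(c)/\chi(1)$, and the sum of $\chi(1)^{-2}$ over nonlinear characters tends to zero; see~\cite{GS,LS}.

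\begin{MainTheorem}
There are sets $\Omega_n\subset S_n^2$ with $|\Omega_n|/(n!)^2\to1$ such that two surfaces given by pairs in $\Omega_n$ belong to the same $\SL(2,\Z)$-orbit if and only if they belong to the same stratum and have the same monodromy group.
\end{MainTheorem}

\begin{proof}
The pairs which lie in the class assigned to their own invariants form a union of Nielsen classes. By theorems~\ref{th:model} and~\ref{th:transfer} a uniform pair belongs to this union with probability $1-o(1)$.

With probability $1-o(1)$ the commutator has a cycle $z$ of even length. Then $z$ and $cz^{-1}$ are odd permutations with disjoint supports, so their lifts anticommute. Hence conjugation by $z$ preserves $c$ and changes the sign of $\hat c$. It follows that the conditional distribution of the $\SL(2,\Z)$-orbit, given $(\hat c,\epsilon)$, depends only on $\epsilon$ and on the cycle type of $c$.

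For each such cycle type and each $\epsilon$ take the most probable orbit. Let $\Omega_n$ consist of the pairs in these orbits which generate $A_n$ or $S_n$.
\end{proof}

\begin{Corollary}
Let $\mathcal C$ be the conjugacy class of $c$ in $S_n$. With probability tending to one, the Veech group of a random surface has index
$$
\Big(\frac12+o(1)\Big)|\mathcal C|\quad\text{if }\epsilon=+1,\qquad\qquad
\Big(\frac32+o(1)\Big)|\mathcal C|\quad\text{if }\epsilon=-1
$$
in $\SL(2,\Z)$, and its Teichm\"uller curve is defined over $\mathbb Q$.
\end{Corollary}

\begin{proof}
The index is the size of the orbit. By equidistribution of $c$, the stratum of a random surface typically contains $(2+o(1))|\mathcal C|$ surfaces with monodromy $A_n$ or $S_n$, and asymptotically a quarter of them have monodromy $A_n$. By the Main Theorem and Markov's inequality, the orbit typically contains a proportion $1-o(1)$ of the surfaces with its stratum and monodromy group.

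The orbits are the geometric components of a Hurwitz space defined over $\mathbb Q$. The Galois group preserves the stratum, the monodromy group and the size of an orbit. So it fixes any orbit whose proportion exceeds one half.
\end{proof}

\subsection*{Final comments and open problems}

Two elementary ideas in the proof are borrowed. Cylinders of coprime lengths can be twisted independently, as in~\cite{HL}. A cycle can be isolated by taking a power of a permutation, a classical device used for instance in~\cite{BBS}. Shears of single cylinders were studied as moves in their own right by Delecroix and Legrand-Duchesne~\cite{DLD}.

The Main Theorem is a statement about almost all surfaces. It gives no information on a fixed stratum, since that contains a vanishing proportion of all surfaces with $n$ squares. It would be interesting to describe the exceptional surfaces, and to prove the analog for quadratic differentials with nontrivial linear holonomy.

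\section{Preliminaries on characters and on random gluings}
\label{s:prelim}

Throughout, $n$ is large and $L=\log n$. \emph{Few} means at most $L^A$, and \emph{long} means of length at least $n/L^A$, for some constant $A$. The constants in a conclusion depend only on those in the hypotheses. A probability is \emph{negligible} if it is $O(n^{-A})$ for every $A$.

\subsection{Characters}

Let $\supp h$ be the number of points moved by $h$. The \emph{level} of a partition $\lambda$ of $n$ is $\lev\lambda=n-\max(\lambda_1,\lambda_1')$, where $\lambda'$ is the conjugate partition. We use Roichman's bound in the following form.

\begin{NNTheorem}[Roichman~\cite{Roichman}]
There is a constant $b>0$ such that for all $n>4$, all $\lambda$ and all $h\in S_n$,
\begin{equation}
\label{eq:roichman}
|\chi_\lambda(h)|/\chi_\lambda(1)\le\exp(-b\cdot\lev\lambda\cdot\supp h/n).
\end{equation}
\end{NNTheorem}

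For a real class function $f=\sum a_\lambda\chi_\lambda$ and a uniform $g\in S_n$ one has
\begin{equation}
\label{eq:correlation}
\E\,f(g)f(gh)=\sum_\lambda a_\lambda^2\,\chi_\lambda(h)/\chi_\lambda(1).
\end{equation}
Up to sign, $\chi_\lambda(g)$ depends only on the numbers of cycles of $g$ of lengths at most $\lev\lambda$. Comparing $g$ with an $n$-cycle, we see that
\begin{equation}
\label{eq:hooks}
\chi_\lambda(g)^2=\begin{cases}1&\text{if $\lambda$ is a hook,}\\0&\text{otherwise,}\end{cases}
\qquad\text{if all cycles of $g$ are longer than }\lev\lambda.
\end{equation}

\subsection{Diagrams}

A \emph{diagram} is a pair $D=(\sigma,\sigma')$ of permutations of equal sign, called its \emph{lower} and \emph{upper} sides. The diagram of $(\sigma,\tau)$ is $(\sigma,\tau\sigma\tau^{-1})$. We write
$$D\rho=(\sigma\rho,\sigma'\rho).$$
This operation preserves $c=\sigma'\sigma^{-1}$. If $x,y$ lie on a lower cycle, the \emph{arc} $(x,y]$ consists of $\sigma x,\sigma^2x,\dots,y$. Upper arcs are defined in the same way.

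A diagram is \emph{coprime} if its two sides have the same cycle lengths, and these are odd, greater than one and pairwise coprime. A \emph{cylinder} $(C,C')$ then consists of a lower and an upper cycle of equal length. A solution of $\tau\sigma\tau^{-1}=\sigma'$ amounts to a \emph{twist} for each cylinder, that is, a bijection $C\to C'$ respecting the cyclic orders. By the Chinese remainder theorem the solutions form one coset $\tau\langle\sigma\rangle$. So a coprime diagram determines a Nielsen class, with $\epsilon=\sgn\tau$. We write $D_1\sim D_2$ when the classes coincide.

\subsection{Lengths of the cylinders}
\label{ss:lengths}

Let $J=\lceil L^2\rceil$. The numbers $n-r$ with $J\le r\le2J$ have $O(L^3)$ prime divisors in all. Fix a prime $p\in[L^4,2L^4]$ dividing none of them. Let $m$ be an even integer closest to $n/L^{20}$.

Form a list of even numbers, called \emph{totals}. It contains $p^2+1$ copies of $m+2^j$ for each $j$ with $2\le2^j<m$. It also contains as many copies of $m$ as are needed to make
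$$R=n-(\text{sum of the list})$$
lie in $[n/L^{15},2n/L^{15}]$. The copies of $m$ add up to $(1-o(1))n$.

\begin{Lemma}
\label{lm:primes}
There is a set $\cP$ of odd primes, all long, with the following properties. It consists of disjoint \emph{packs} of $p-1$ primes, whose sums are the totals in the list, and, when $n$ is even, of one extra prime smaller than $m$. If $\ell,\ell'\in\cP$ and $k,k'$ are integers with $|k\ell|,|k'\ell'|\le n$, then $k\ell+k'\ell'$ is different from $m$, from the powers of two, from $R$, and from $R+t$ for every total $t$.
\end{Lemma}

\begin{proof}
There are few coefficients $k,k'$ and few forbidden values, so each new prime has to avoid few numbers. Choose the extra prime, and the first $p-4$ primes of each pack, one at a time in $[m/4p,m/2p]$.

In each pack an odd remainder $t'\ge m/2$ is left. By Vinogradov's theorem~\cite[Chapter 3]{Vaughan} it has at least $\mathrm{const}\cdot t'^2/L^3$ representations as a sum of three primes. At most $3t'^2/L^4$ of them have a summand smaller than $t'/L^4$. Each of the few remaining conditions, including distinctness, involves at most two summands and excludes $O(t')$ representations. Hence an admissible one exists.
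\end{proof}

The packs are also called \emph{blocks}. For even $n$ we add one more block, obtained from a pack of total $m$ by replacing one member with the extra prime. So the blocks cover $\cP$.

\begin{Definition}
A \emph{state} is a diagram having, on each side, one \emph{spare} cycle of each length in $\cP$, except possibly for the lengths in one block (the same on both sides), and one more cycle. These last two cycles form the \emph{main cylinder} $(B,B')$. The state is \emph{full} if no block is missing. We denote by $\cK_n$ the conjugacy class of the sides of a full state.
\end{Definition}

Call a number in $[1,n]$ \emph{bad} if it is divisible by a prime from $\cP$. The length $W$ of a main cylinder is odd and is of order $n/L^{15}$. It equals $R$ or $R+t$, possibly diminished by one prime from $\cP$. By lemma~\ref{lm:primes} it is not bad. Thus states are coprime.

\subsection{Partial gluings}

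Fix permutations $\sigma,\sigma'$ of equal sign on two $n$-element sets $X,Y$. A bijection $\varphi:Y\to X$ identifies the two sets and produces a diagram $D$. Each point then has a \emph{lower position} in $X$ and an \emph{upper position} in $Y$.

\begin{Definition}
A \emph{partial gluing} prescribes both positions of few points, called \emph{known}. The bijection $\varphi$ is uniformly distributed subject to this condition. The diagrams \emph{of} the partial gluing are the diagrams $D\rho$, where $\rho$ permutes known points.
\end{Definition}

As permutations of $X$ and $Y$, the sides of $D\rho$ do not depend on the random part of $\varphi$. We make new points known by steps of three kinds.
\begin{itemize}
\item[(i)] Name a position and reveal the point which occupies it.
\item[(ii)] Name a subset of $X\times Y$ of size at least $n^2/L^A$, and select uniformly a point whose positions belong to it.
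\item[(iii)] Select uniformly a pair of points at a prescribed distance on one side, such that the first position on this side and both positions on the other side lie in prescribed long arcs.
\end{itemize}
Each step may depend on the known points and on independent random choices.

\begin{Lemma}
\label{lm:select}
Consider a procedure consisting of few such steps. To each possible outcome attach an event which has probability at most $\delta$ in the partial gluing given by this outcome. Then the probability that the procedure fails, or that the event attached to its actual outcome occurs, is at most $2\delta$ plus a negligible term.
\end{Lemma}

\begin{proof}
A step of kind (i) is ordinary conditioning. In the other steps the number of candidates has mean $M\ge n/L^{O(1)}$. It changes by at most $4$ when $\varphi$ is composed with a transposition. By Maurey's inequality~\cite{Maurey} it is at least $M-n^{2/3}$, except with probability $O(\exp(-\mathrm{const}\cdot n^{1/3}))$.

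Suppose that events $F_e$ have probability at most $\delta$ conditionally on $e$ being a candidate. Apart from the exception above, the event attached to the selected candidate has probability at most
$$
\frac1{M-n^{2/3}}\sum_e\mathbb P(e\text{ is a candidate})\,\delta\le(1+n^{-1/4})\,\delta .
$$
Apply this to the steps in reverse order. A product of few factors $1+n^{-1/4}$ is less than $2$.
\end{proof}

\emph{In sections~\ref{s:shear}--\ref{s:nonlocal}, assertions about a partial gluing hold outside an event of negligible probability}, uniformly in the partial gluing. We use few of them at a time. By lemma~\ref{lm:select} we may enlarge the set of known points during a proof and forget the new points afterwards.

Points selected in step (ii) are called \emph{fresh}. On each side we may prescribe a long arc containing a fresh point and the parity of its position in this arc. We may also impose few conditions, each of which excludes $O(n)$ pairs of positions.

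A \emph{gap} is an arc between consecutive known points. When a construction introduces fresh points repeatedly, we first decide their order and parities inside the original long gaps. Only then do we select them, roughly evenly spaced. In this way all gaps adjacent to fresh points are long, with one constant $A$.

\subsection{Joining cycles}

\begin{Lemma}
\label{lm:link}
Let $B$ and $B'$ be unions of long lower and upper cycles of a diagram $D$, the two numbers of cycles having the same parity. There is a permutation $\rho$ of few fresh points of $B\cap B'$ such that $B$ and $B'$ are cycles of $D\rho$. If a long arc is given in each cycle, the fresh points can be taken in these arcs.
\end{Lemma}

\begin{proof}
If both sides have several cycles, use a transposition which joins two cycles on each side. Otherwise one side has one cycle and the other has an odd number. Use a $3$-cycle whose points are in the cyclic order of the single cycle and lie in three different cycles on the other side. Repeat.
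\end{proof}

We shall use the following remark twice.
\begin{itemize}
\item[$(\ast)$] If a set is divided into two nonempty parts in two ways, then some two elements are separated by both divisions.
\end{itemize}

Call a diagram $T$ \emph{split} if each of $B,B'$ is a union of two of its cycles, all four containing long gaps. A transposition $t$ of known points of $B\cap B'$ \emph{joins} $T$ if $B$ and $B'$ are cycles of $Tt$.

\begin{Lemma}
\label{lm:chain}
Let $\rho$ permute known points of $B\cap B'$, and let $B,B'$ be cycles both of $D$ and of $D\rho$. After adding fresh points, one can pass from $D$ to $D\rho$ in few steps $Tt\to Tu$, where $T$ is split and $t,u$ join $T$.
\end{Lemma}

\begin{proof}
For each point $x$ moved by $\rho$ take a fresh point $x^*$, and let $\omega=\prod(x\,x^*)$. Then $\rho=\omega\rho^*\omega$, where $\rho^*$ permutes fresh points. Expand the three factors into transpositions, to get $\rho=t_1\cdots t_r$, and put $P_i=Dt_1\cdots t_i$.

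Each $P_i$ has the form $D\gamma$ or $D\rho\gamma$, where for every point $x$ moved by $\gamma$ one of $x,\gamma(x)$ is fresh. The cycle through $x$ contains the gap ending at $x$ and the gap starting at $\gamma(x)$. So all cycles of $P_i$ in $B$ and $B'$ contain long gaps.

We argue by induction on the even number $r$ for sequences with this property. If $r\ge2$, the diagrams $P_1$ and $P_{r-1}$ are split. By $(\ast)$, applied to the long gaps on each side, some transposition $u$ of fresh points joins both. Then $P_1u$ is one step from $P_0$, and $P_{r-1}u$ is one step from $P_r$. Since $u$ commutes with the $t_i$ and its points are fresh, the induction hypothesis applies to $P_1u,\dots,P_{r-1}u$.
\end{proof}

\section{Shearing a single cylinder}
\label{s:shear}

\begin{Definition}
Let $D$ be a coprime diagram of a partial gluing. A \emph{tube} is a $p$-cycle $\alpha$ of known points lying in $p$ different lower cycles, such that $\alpha(x)\in C'$ whenever a point $x$ of $\alpha$ lies in $C$. The corresponding cylinders $(C,C')$ are \emph{crossed} by $\alpha$.

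On each crossed cylinder there is one twist taking $x$ to $\alpha(x)$. The tube is \emph{generic} if these twists take no other known point to a known point.
\end{Definition}

With these twists, $\alpha$ is a vertical cylinder of circumference $p$. The twists of the uncrossed cylinders remain at our disposal.

\begin{Proposition}
\label{pr:shear}
Let $\alpha$ be a generic tube of $D$. Suppose that the uncrossed cylinders have lengths in $\cP$ and total length at least $n/2$. Then $D\sim D\alpha^j$ for every $j$ such that $D\alpha^j$ is coprime.
\end{Proposition}

\begin{proof}
A choice of all twists is a bijection $\theta:X\to Y$, and it gives $\tau=\varphi\theta$. Let $\Theta$ be the set of choices which are determined by $\alpha$ on the crossed cylinders and take no known point to a known point on the others. It is a product set, and it allows at least half of the twists of each uncrossed cylinder.

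For $\theta\in\Theta$ the permutation $\tau$ has $\alpha$ as a cycle, and its other cycles contain no two consecutive known points. Erase the known points from the cycles of $\tau$. We get a permutation $\psi\bar\theta$ of the $N$ unknown points. Here $\psi$ is the uniformly distributed part of $\varphi$. The bijection $\bar\theta$ is not random, and it differs from $\theta$ at few points.

Let $f$ be $N-J$ times the indicator of the permutations in $S_N$ having a cycle of length $N-J$. Then $\E f=1$ and $\E f^2\le n$. By the Murnaghan--Nakayama rule, $\chi_\lambda$ occurs in $f$ only if $\lambda$ is obtained by adding a border strip to the row $(J)$. Apart from $\lambda=(N)$, such a partition has $\lambda_1=J$ or $\lambda_2=J+1$. So its level is at least $J-1$.

Let $Z$ be the average of $f(\psi\bar\theta)$ over $\Theta$, so that $\E Z=1$. Each uncrossed cylinder has length at most $2m$. Two independent elements $\theta_1,\theta_2$ of $\Theta$ agree on $J$ uncrossed cylinders with probability at most $(L^{O(1)}/n)^J$. Otherwise $\supp(\bar\theta_1^{-1}\bar\theta_2)\ge n/5$. By \eqref{eq:roichman} and \eqref{eq:correlation},
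$$
\operatorname{Var}Z\le n\Big(e^{-b(J-1)/5}+(L^{O(1)}/n)^J\Big),
$$
which is negligible. Hence, outside a negligible event, $Z>0$ and some $\psi\bar\theta$ has a cycle of length $N-J$.

The corresponding $\tau$ consists of $\alpha$, of some cycles of total length $r\in[J,2J]$, and of one cycle of length $n-p-r$. By the choice of $p$, only $\alpha$ has length divisible by $p$. Therefore $\alpha^j$ is a power of $\tau$, and $(\sigma\alpha^j,\tau)$ lies in the Nielsen class of $(\sigma,\tau)$. Its diagram is $D\alpha^j$.
\end{proof}

\subsection*{Inserting a block}

Let $(C_0,C_0')=(B,B')$, and let $(C_i,C_i')$, $1\le i<p$, be the cylinders of a block. Select in turn fresh points $u_i\in C_i\cap C'_{i-1}$, with indices modulo $p$. Then $u=(u_0\,u_1\dots u_{p-1})$ is a tube. It is generic provided that each twist avoids few values. We ensure this when selecting the later of the two points which determine that twist.

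In $Du$ the lower cycles of the block are inserted into $B$ right after $u_0$, and the upper cycles are inserted into $B'$ right after $u_1$. \emph{The two places of insertion can be chosen independently.} By proposition~\ref{pr:shear} we have $D\sim Du$, as long as the length of the main cylinder is not bad before or after the insertion and stays below $n/2$.

\section{Surgeries on the main cylinder: local constructions}
\label{s:local}

The sides of a state have distinct odd cycle lengths, so their conjugacy class splits into two classes of $A_n$. Label these by $\pm1$, and let $\kappa,\kappa'$ be the labels of $\sigma,\sigma'$. Then $\epsilon=\kappa\kappa'$.

\subsection{The basic surgery}

If $x,y,z$ are in this cyclic order on $B$ and on $B'$, multiplication by $(x\,y\,z)$ exchanges the arcs $(x,y]$ and $(y,z]$ on both sides.

\begin{Proposition}
\label{pr:surgery}
Let $D$ be a state of a partial gluing.
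\begin{itemize}
\item[(a)] Let $x,y,z\in B\cap B'$ be known points in this cyclic order on both sides. Suppose that on both sides the arcs $(x,z]$ and $(z,x]$ are long and the second has even length. Then $D\sim D(x\,y\,z)$.
\item[(b)] After adding fresh points, $D$ is equivalent to a state with the same spare cycles and the opposite value of $\kappa$.
\end{itemize}
\end{Proposition}

\begin{proof}
We cut the main cylinder into $p$ cylinders and reassemble them differently. To give the lower and upper pieces equal lengths, we insert packs before cutting and remove them at the end. We first prove (a).

\emph{Cutting points.} Put $a_0=z$ and $a_{p-1}=x$. Select fresh points $a_1,\dots,a_{p-2}$, in this order in $(z,x]$ on both sides. Let $g_i$ and $g'_i$ be the lower and upper lengths of $(a_{i-1},a_i]$, with indices modulo $p$. By the hypotheses we can make all of them odd and long. Let
$$\alpha=(a_0\,a_1\dots a_{p-1}),\qquad\beta=(y\,a_1\dots a_{p-1}),$$
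so that $\alpha^{-1}\beta=(x\,y\,z)$.

\emph{Lengths.} Choose distinct primes $q_0,\dots,q_{p-1}$ in $[n/L^7,2n/L^7]$ such that no number $\sum q_i-km$ with $k\ge0$ is bad. This excludes few values of the last prime. There are even numbers $N_{ij}\ge2Lm$ with
$$
\sum_jN_{ij}=q_i-g_i,\qquad\sum_iN_{ij}=q_j-g'_{j+2}.
$$
Indeed, the prescribed row and column sums are even, are much larger than $pLm$, and have the same total.

Write the remainder of $N_{ij}$ modulo $m$ in base two. This expresses $N_{ij}$ as a sum of totals in which each $m+2^k$ is used at most once. So we can assign to the $p^2$ pairs $(i,j)$ disjoint collections of packs of $D$, with sums $N_{ij}$.

\emph{Insertions.} Choose one long gap in each of the $2p$ arcs. Insert the packs assigned to $(i,j)$ into the chosen gap of the lower arc ending at $a_i$, and into the chosen gap of the upper arc ending at $a_{j+2}$.

To avoid bad lengths, begin with the packs of totals different from $m$. Suppose that the current length is $w$, the next total is $t$, and $w+t$ is bad. By lemma~\ref{lm:primes}, two bad numbers do not differ by $m$ or by a power of two. So neither $w+m$ nor $w+m+t$ is bad, and we first insert one of the assigned packs of total $m$. There are enough of these, since all but $O(p^2L)$ of the more than $L^{16}$ assigned packs have total $m$. When only packs of total $m$ are left, the lengths have the form $\sum q_i-km$.

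Let $\upsilon$ be the product of the tubes used. Their points are distinct, and differ from $y$ and from the $a_i$. Hence the same tubes perform the same insertions starting from $D\alpha^{-1}\beta$. We make them generic for both sequences of insertions, and obtain
\begin{equation}
\label{eq:insert}
D\sim D\upsilon,\qquad D\alpha^{-1}\beta\sim D\alpha^{-1}\beta\upsilon=D\upsilon\alpha^{-1}\beta .
\end{equation}

\emph{Cutting and reassembling.} In $D^*=D\upsilon\alpha^{-1}$ each enlarged arc is closed up into a cycle. The lower cycle through $a_i$ and the upper cycle through $a_{i+2}$ both have length $q_i$. So $D^*$ is coprime, and $\alpha^2$ and $\beta^2$ are tubes of $D^*$. They cross cylinders of total length $o(n)$. If they are generic, proposition~\ref{pr:shear} gives
$$D\upsilon=D^*\alpha\sim D^*\sim D^*\beta .$$
Together with \eqref{eq:insert} this proves (a).

\emph{Genericity.} In each new cylinder we must prevent a known lower position and a known upper position from having the same nonzero offset from the points of the tube.

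Consider first the points known in $B$ or $B'$ before the insertions. The offset from $a_i$ of such a lower position $v$ is represented by one of the original signed distances $v-a_i$ and $v-a_{i-1}$, according to whether $v$ comes after or before the chosen gap. These have opposite signs and absolute values less than $W<q_i/2$. The same holds on the upper side. So a coincidence for $\alpha^2$ is an equation
$$v-a_k=v'-a_{k+2}$$
between a lower and an upper signed distance. At least one of $a_k,a_{k+2}$ is fresh, so we can avoid all these equations when selecting the cutting points.

For $\beta^2$ only two twists are different. The offsets from $y$ take few possible values, which do not depend on the fresh points. They are compared with distances from $a_1,a_2,a_{p-3}$ or $a_{p-2}$, which are fresh. So these coincidences can be avoided too.

For the other positions, reserve in advance a separate long arc for each pack in each of its two gaps. The final location of every known position contributed by this pack is then fixed at one of the selections $u_0,\dots,u_{p-1}$. It is an injective function of the position, on the same side, of the point selected at that step. Thus each possible coincidence excludes $O(n)$ pairs of positions at one selection, and we avoid them all.

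\emph{Proof of} (b). Select fresh points $x,z$ satisfying the hypotheses of (a). Repeat the construction with $\alpha^j$ in place of $\beta$, where $j$ is a primitive root modulo $p$; only the tube $\alpha^2$ of $D^*$ is needed. We get $D\sim D\alpha^{j-1}$. The new main cycle is obtained by permuting $p$ arcs of odd lengths according to $i\mapsto ji$. This is a cycle of even length $p-1$, so $\kappa$ changes.
\end{proof}

\subsection{Parities}

A lift of a permutation $\sigma$ with $k$ cycles can be written as a product of $n-k$ vectors $[a,b]$. They form a basis of the space $V_\sigma\subset\R^n$ of vectors with zero sum on each cycle. The part of top degree of the lift is their exterior product. So the two lifts correspond to the two orientations of $V_\sigma$.

For a side of a state, order the cycles by length. Their indicator vectors and the standard orientation of $\R^n$ then orient $V_\sigma$ and single out a lift $\nu(\sigma)$. Conjugation by a lift of $\tau$ takes $\nu(\sigma)$ to $\sgn(\tau)\,\nu(\tau\sigma\tau^{-1})$. Hence
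$$
\hat c=\epsilon\,\eta,\qquad\text{where }\eta=\nu(\sigma')\nu(\sigma)^{-1}.
$$
The \emph{type} of a state is the triple $(\kappa,\kappa',\eta)$. For given $c$ there are eight types. The three signs by which the types of two states $D$ and $D\rho$ differ are computed on $X$ and on $Y$ separately. So they do not depend on the random part of the gluing.

\begin{Lemma}
\label{lm:eight}
Let $T$ be a split diagram with the spare cycles of a state. Then the states $Tt$, where $t$ joins $T$, realize all eight types once fresh points are added. Two of them having the same type are equivalent.
\end{Lemma}

\begin{proof}
Let $T=(\pi,\pi')$ and $t=(a\,b)$, and fix lifts $\hat\pi,\hat\pi'$. Modulo $V_\pi$, the vector $[a,b]$ depends only on which of the two lower cycles contains $a$, and the two cases give opposite vectors. So $\nu(\pi t)=\pm\hat\pi\,[a,b]$, with opposite signs in the two cases. The same holds on the upper side.

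The points $a$ and $b$ match the two lower cycles with the two upper cycles. We conclude that $\eta(Tt)=\pm\hat\pi'\hat\pi^{-1}$ depends only on this matching, and is different for the two possible matchings.

Now replace $a$ by a fresh point $a^*$ in the same lower and upper cycles. This multiplies $Tt$ by $(b\,a^*a)$. On each side the three points cut the main cycle into long arcs of lengths $r,s,w$. Here $r+s$ and $w$ are the lengths of the cycles of $T$ through $a$ and $b$. The arcs of lengths $r$ and $s$ are exchanged, which multiplies the label of this side by $(-1)^{rs}$.

Exactly one of $r+s$ and $w$ is even. So $\kappa(Tt)$ depends only on the parity of the position of that point of $t$ which lies in the even lower cycle, and it changes with this parity. The same holds for $\kappa'$. Thus the type is equivalent to the matching together with two parities, and all eight types occur.

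If the replacement of $a$ by $a^*$ preserves the type, then on each side two of the three arcs are even. Hence one arc is even on both sides, and proposition~\ref{pr:surgery}(a) applies. Two transpositions of the same type can be changed into a common fresh one by such replacements.
\end{proof}

\begin{Proposition}
\label{pr:main:cylinder}
Two states of a partial gluing with the same spare cycles and the same invariants are equivalent. So are two full states with the same invariants whose spare cycles coincide outside one block.
\end{Proposition}

\begin{proof}
The second assertion follows from the first by inserting the block into both main cylinders. For the first, proposition~\ref{pr:surgery}(b) allows us to assume that the two states have the same $\kappa$, and hence the same type $v$. They differ by a permutation which fixes all points of the spare cycles.

Let $D$ be a state with these spare cycles, and let $t$ be a transposition such that $Dt$ is split. By lemma~\ref{lm:eight} the states $Dtw$ of type $v$ lie in one Nielsen class, which we denote by $[D,t]$. We claim that it does not depend on $t$.

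Given $t_1,t_2$, it suffices to find disjoint transpositions $w_1,w_2$ of fresh points such that
\begin{equation}
\label{eq:three}
Dt_1w_1,\qquad Dw_1w_2,\qquad Dt_2w_2
\end{equation}
are states of type $v$. Indeed, disjoint transpositions commute, so then $[D,t_1]=[D,w_1]=[D,w_2]=[D,t_2]$.

By $(\ast)$, on each side there are two long gaps separated both by $t_1$ and by $t_2$. On each side put one point of $w_1$ and one point of $w_2$ in each of these gaps, so that the four points alternate. Then all three diagrams \eqref{eq:three} are states.

Each $w_i$ can match the lower gaps with the upper gaps in two ways. Choose the way which gives $Dt_iw_i$ the required $\eta$. There are two alternating orders on the lower side, and they give opposite values of $\eta(Dw_1w_2)$. Choose the required one. By the proof of lemma~\ref{lm:eight}, these three values do not depend on the parities of the new positions.

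The required $\kappa(Dt_iw_i)$ is obtained by fixing the lower parity of one point of $w_i$. The four points cut $B$ into four arcs, of which one or three are odd. Multiplication by $w_1w_2$ reverses the order of three consecutive arcs, so it changes $\kappa$ exactly when three of the four arcs are odd. The two points whose parities are still free are neighbors. By moving them we can give three consecutive arcs any parities with a fixed sum. So both cases occur, and we obtain the required $\kappa(Dw_1w_2)$. The upper parities are chosen in the same way. This proves the claim.

The class $[D,t]$ is clearly the same for $D=Tt$ and for $Tu$ with the transposition $u$. By the claim and lemma~\ref{lm:chain}, it is the same for our two states. Finally, a state $D=Dtt$ of type $v$ belongs to $[D,t]$.
\end{proof}

\section{Moving the spare cylinders: nonlocal constructions}
\label{s:nonlocal}

\subsection{Cutting spare cylinders out of one cycle}

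Let $K=|\cP|$, let $W$ be the length of the main cylinder of a full state, and put $r=\lfloor W/100K\rfloor$. Let $U$ be a diagram whose sides are $n$-cycles.

A \emph{layout} on $U$ consists of one arc of length $\ell+r$ on each side for each $\ell\in\cP$. These arcs, called \emph{slots}, must be disjoint on each side. They leave at least $W/2$ points free, which is much more than the length of a slot.

A \emph{system of cuts} consists of two known points $e,f$ in each slot, with $(e,f]$ contained in the slot and of length $\ell$. We require that on the opposite side each of these points is the end of a long arc which meets no slot and contains no other point of the system. Systems of cuts are provided by selections of kind (iii). On the opposite side, the selected points can be kept at long distances from all points known earlier.

Multiply $U$ by all the transpositions $(e\,f)$. Each arc $(e,f]$ becomes a cycle, and all other cycles are long. Join the latter by lemma~\ref{lm:link}, and adjust the type by lemma~\ref{lm:eight}. We obtain full states with these spare cycles and with all four values of $(\hat c,\epsilon)$ over $c$. Any full state with these spare cycles is said to be \emph{cut from} $U$.

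\begin{Lemma}
\label{lm:cut}
\begin{itemize}
\item[(a)] From a diagram $D$ with few cycles, a procedure of few steps produces four full states $D\rho$, one for each value of the invariants.
\item[(b)] After adding fresh points, every full state is cut from some $U$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Reveal a point in each lower and each upper cycle. For each such point $x$ take a fresh $x^*$, and multiply $D$ by $\prod(x\,x^*)$. All cycles become long, as in the proof of lemma~\ref{lm:chain}. Join them into $n$-cycles by lemma~\ref{lm:link}, and cut.

(b) For each lower spare cycle $C$ select $e\in B\cap B'$ and $f\in C\cap B'$. Do the same for the upper spare cycles, with the sides exchanged. This uses $3K$ positions in $B$ and $3K$ in $B'$, which we take at mutual distances at least $3r$.

Multiplication by the transpositions $(e\,f)$ turns each spare cycle into an arc $(e,f]$. Extend it to a slot starting at $e$. Every cycle contains a long arc outside the slots. Lemma~\ref{lm:link}, applied in these arcs, gives the required $U$.
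\end{proof}

\begin{Proposition}
\label{pr:local}
Two full states of a partial gluing with the same invariants are equivalent.
\end{Proposition}

\begin{proof}
All states below are taken with the given invariants. By proposition~\ref{pr:main:cylinder}, the class of a state cut from $U$ depends only on the system of cuts, and it does not change when one cut is replaced. Two systems for the same layout can both be changed, one cut at a time, into a newly selected system. So the class depends only on the layout.

Suppose that two layouts differ in one slot. Select cuts whose positions on the opposite side avoid the slots of both. We get systems for the two layouts which differ in one cut, so the two classes coincide.

Any two layouts are joined by few relocations of single slots. Indeed, push the slots together into a train. The free arc allows one to exchange two neighbors in three moves, and to shift the train by any distance up to $W/4$ in $K$ moves. Hence the class depends only on $U$.

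Suppose that $U$ and $U\rho$ both consist of $n$-cycles and that $\rho$ moves at most four points. There is a layout avoiding these points, and a system of cuts which serves for both diagrams. So they give the same class. By lemma~\ref{lm:chain}, with $B$ and $B'$ equal to the set of all points, any two diagrams of the partial gluing which consist of $n$-cycles give the same class. Lemma~\ref{lm:cut}(b) completes the proof.
\end{proof}

\subsection{A path to an independent diagram}

\begin{proof}[Proof of theorem~\ref{th:model}]
Let $D_0$ be the diagram of a model pair. Its sides are independent and uniform in $\cK_n$. Put $\rho_0=\mathrm{id}$ and $\rho_s=\rho_{s-1}(j_s\,s)$, where the $j_s\in\{1,\dots,s\}$ are uniform and independent of everything else. Then $\rho_s$ is uniform in $S_s$. Put $D_s=D_0\rho_s$ for $s\le n$.

Apply the procedure of lemma~\ref{lm:cut}(a) to each $D_s$, with independent random choices. It starts by revealing a uniformly chosen point of each cycle, taking the cycles in random order. It then follows a fixed rule in the coordinates given by these points. Thus the distribution of its output depends only on $D_s$.

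We claim that, outside a negligible event, the states obtained from $D_s$ and $D_{s+1}$ with equal invariants are equivalent. Let $\ell_0=\min\cP$ and $s_0=\lceil KL^2n/\ell_0\rceil$, so that $s_0$ is few.

For $s<s_0$, regard $D_0$ as a partial gluing in which the points $1,\dots,s_0$ are known. The claim follows from lemma~\ref{lm:select} and proposition~\ref{pr:local}. These also show that $D_0$ is equivalent to one of the states obtained from it.

Let $s\ge s_0$. Suppose first that $D_s$ is replaced by a uniformly distributed diagram. Outside a negligible event its sides have at most $L^2$ cycles. Conditionally on the two cycle types it is a partial gluing, and the same argument applies. By the Cauchy--Schwarz inequality it remains to show that the density $F_s$ of $D_s$, relative to the uniform measure on $S_n^2$, has norm $O(n)$ in $L^2$.

Let $f=\sum\chi_\lambda(\cK_n)\chi_\lambda$ be the density of the uniform measure on $\cK_n$. We have $\sum\chi_\lambda(\cK_n)^2\le n^{K+1}$, since this sum is the order of the centralizer. By \eqref{eq:correlation},
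$$
\|F_s\|_2^2=\E\Big(\sum_\lambda\chi_\lambda(\cK_n)^2\,\frac{\chi_\lambda(h)}{\chi_\lambda(1)}\Big)^2,
$$
where $h$ is uniform in $S_s$. By \eqref{eq:hooks} the levels below $\ell_0$ contribute at most $n$ to the inner sum. If $\supp h\ge s_0/2$, the other levels contribute at most $n^{K+1}e^{-bKL^2/2}\le1$, by \eqref{eq:roichman}. Otherwise $h$ has at least $s_0/2$ fixed points in $\{1,\dots,s\}$. This has probability at most $1/\lceil s_0/2\rceil!\le n^{-2K-2}$. The claim follows.

There are $n$ values of $s$. So, outside a negligible event, $D_0$ is equivalent to the state with the same invariants obtained from $D_n$. But $D_n=(g,cg)$, where $g=\sigma\rho_n$ is uniform and independent of $(\sigma,\tau)$. Hence this state is a function of $(\hat c,\epsilon)$ and of random choices independent of $(\sigma,\tau)$. Fix these choices so that the probability of failure is at most its mean. This defines $\cN(\hat c,\epsilon)$.
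\end{proof}

\appendix
\section{From a random surface to the model cusp}

We prove theorem~\ref{th:transfer} by twisting alternately in the two directions. Each twist produces more cylinders of prime length, and these give more freedom for the next one. For a permutation $\sigma$, let $\delta(\sigma)$ be the proportion of elements $h\in\langle\sigma^2\rangle$ with $\supp h<n^{2/5}$.

\begin{Lemma}
\label{lm:exchange}
Let $\sigma$ have few cycles. Let $\mu_0$ be the uniform measure on a coset of $A_n$. Let $\mu$ be a conjugation invariant probability measure with density at most $M$ relative to $\mu_0$, carried by permutations all of whose cycles are longer than $n^{2/3}$. Suppose that $\log M\le L^{O(1)}$ and $M\delta(\sigma)\to0$. Then $\mu(E)-\mu_0(E)\to0$, uniformly over sets $E$ with $E\sigma^2=E$.
\end{Lemma}

\begin{proof}
Let $f$ be the density, and let $\bar f(\tau)$ be the mean of $f(\tau h)$ over $h\in\langle\sigma^2\rangle$. Then $\mu(E)=\int_E\bar f\,d\mu_0$. Put $a_\lambda=\int\chi_\lambda\,d\mu$, so that $\sum a_\lambda^2\le2M$. Since $h$ is even, \eqref{eq:correlation} gives
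$$
\int(\bar f-1)^2\,d\mu_0=\frac12\sum_{\lev\lambda>0}a_\lambda^2\ \frac{\E\,\chi_\lambda(h)}{\chi_\lambda(1)} .
$$
By \eqref{eq:roichman}, the levels above $n^{2/3}$ contribute at most $M\big(\delta(\sigma)+\exp(-bn^{1/15})\big)=o(1)$.

By \eqref{eq:hooks}, at each level $j\le n^{2/3}$ only two conjugate hooks remain, and they contribute equally. The mean number of fixed points of $h$ is at most twice the number of cycles of $\sigma$. So $\supp h<n/2$ has probability at most $L^{O(1)}/n$. By \eqref{eq:roichman}, each level $j\ge L^2$ therefore contributes at most $L^{O(1)}/n$.

For $j<L^2$ we use that the hook $(n-j,1^j)$ is the $j$-th exterior power of the standard representation. So $\E\,\chi_\lambda(h)$ is at most the number of orbits of $\langle\sigma^2\rangle$ on subsets of size $j$. Divided by $\chi_\lambda(1)=\binom{n-1}j$, this is at most twice the probability that a random such subset is invariant under $h$. For that, a point of the subset must be fixed or be sent to one of the other $j-1$ points. This again has probability at most $L^{O(1)}/n$. Summing over $j\le n^{2/3}$ gives $o(1)$.
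\end{proof}

\begin{proof}[Proof of theorem~\ref{th:transfer}]
For $\sqrt L\le k\le4K$ define a measure $\mu_k$ on a given coset of $A_n$ as follows. Choose uniformly $k$ distinct primes in $[n/4k,n/2k]$ as cycle lengths. Let the remaining $n'\ge n/2$ points form one cycle, or two cycles of which the shorter has length $\lfloor n'/3\rfloor$, as the sign requires. Take a uniform permutation of this type.

There are at least $(n/5k^2L)^k$ choices of primes, and each centralizer has order at most $n^2(n/2k)^k$. A power $\sigma^{2t}$ moves fewer than $n^{2/5}$ points only if all $k$ primes divide $t$. Arguing in the same way for $\cK_n$, we obtain the following bounds.
$$
\begin{array}{|c|c|c|}
\hline
\text{measure}&\log M&-\log\delta(\sigma)\\
\hline
\mu_k&O(L+k\log L)&\ge kL/2\\
\text{uniform on }\cK_n&\le(K+1)L&\ge KL/2\\
\hline
\end{array}
$$

With probability $1-o(1)$ a uniform permutation has $(1+o(1))L$ cycles and, by the theorem of Erd\H os and Tur\'an~\cite{ET}, has order $\exp((\frac12+o(1))L^2)$. Its cycles shorter than $n^{2/5}$ contribute at most $\exp((\frac25+o(1))L^2)$ to the order. Hence it satisfies $-\log\delta(\sigma)\ge L^2/20$.

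Choose $\lceil\sqrt L\rceil=k_1<\dots<k_d=4K$ with consecutive ratios at most $\sqrt L$ and with $d$ bounded. Consider the sequence
$$
\mu_0,\ \mu_{k_1},\ \dots,\ \mu_{k_d},\ \text{uniform on }\cK_n .
$$
Assign its members alternately to $\sigma$ and to $\tau$, the last one to $\sigma$. Take them on $A_n$ for $\sigma$, and on the coset of sign $\epsilon$ for $\tau$. For a member $\mu$, let $P_\mu$ be the distribution of the pair in which the assigned permutation has distribution $\mu$ and the other is independent and uniform on its coset.

Let $\mu,\mu'$ be consecutive members. We compare the probabilities of a union of Nielsen classes under $P_\mu$, under the product of $\mu$ and $\mu'$, and under $P_{\mu'}$. Apply lemma~\ref{lm:exchange} with one permutation fixed, and then with the other fixed. The bounds above give $M\delta\to0$ in both cases. (When $\mu=\mu_0$, the product is $P_{\mu'}$ and the second comparison is not needed.) So the three probabilities differ by $o(1)$.

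The last distribution $P_\mu$ is that of a model pair with the given $\epsilon$. The first is that of a uniform pair with signs $(+1,\epsilon)$. Nielsen moves identify the sets of pairs with signs $(+1,-1)$, $(-1,-1)$ and $(-1,+1)$. This proves the theorem.
\end{proof}

\end{document}
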